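\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathsf K}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\begin{document}

\title[Coulomb gases on curves with corners]{Coulomb gases on curves with corners via orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\beta>0$ we determine, up to a bounded factor, the partition function of $n$ Coulomb charges on a piecewise analytic Jordan curve without cusps. Each corner contributes a power of $n$ that depends only on its angle and on $\beta$. The estimates are uniform as $\beta\to\infty$, so they also give the exact order of the discriminant of the Fekete points. Earlier results for this gas do not allow corners. The proof uses the martingale that the Szeg\H{o} recursion attaches to the circular $\beta$ ensemble.
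\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the Coulomb gas confined to a Jordan curve $\Sigma\subset\mathbb C$. We assume that $\Sigma$ consists of finitely many regular analytic arcs, each of which continues analytically past its endpoints. The arcs meet at points $w_1,\dots,w_M$ with interior angles $\pi\theta_1,\dots,\pi\theta_M$, where $M\ge1$ and $0<\theta_p<2$. The value $\theta_p=1$ is allowed. For $\beta>0$ and $s=(s_1,\dots,s_M)\in[0,\infty)^M$, the partition function is
\begin{equation}\label{Z}
Z_n^\beta(\Sigma,s)=\int_{\Sigma^n}\prod_{i<j}|x_i-x_j|^\beta\prod_{j=1}^n\prod_{p=1}^M|x_j-w_p|^{s_p}\,|dx_1|\cdots|dx_n|.
\end{equation}
The case of main interest is $s=0$. On the unit circle this is the circular $\beta$ ensemble $C\beta E(n)$, for which
$$Z_n^\beta(S^1)=(2\pi)^n\,\frac{\Gamma(1+\beta n/2)}{\Gamma(1+\beta/2)^n}.$$
Since \eqref{Z} is homogeneous under dilations, we normalize $\Sigma$ to have logarithmic capacity one. For a smooth curve and $s=0$, the ratio of the two partition functions is then known to converge. Our first result describes the effect of corners.

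\begin{thm}\label{main}
Let $\beta_0>0$. There is a constant $C=C(\Sigma,s,\beta_0)$ such that for all $\beta\ge\beta_0$ and $n\ge2$,
$$\Biggl|\log\frac{Z_n^\beta(\Sigma,s)}{Z_n^\beta(S^1)}-\kappa\log n\Biggr|\le C\beta,$$
where
\begin{equation}\label{kappa}
\kappa=\kappa(s)=\sum_{p=1}^M\Biggl(\frac{(1-\theta_p)^2}{12\,\theta_p}
+\frac{\bigl[(1-\frac\beta2)(1-\theta_p)+s_p(2-\theta_p)\bigr]^2}{2\beta(2-\theta_p)}\Biggr).
\end{equation}
\end{thm}

\begin{remark}
Let $x_1,\dots,x_n$ be a sample from the gas with $s=0$, and let $P_n(w)=\prod_j(w-x_j)$. The theorem shows that $\E\prod_p|P_n(w_p)|^{s_p}$ is comparable to $n^{\kappa(s)-\kappa(0)}$. At the formal value $\theta_p=0$, which represents the end of an interval, $\partial\kappa/\partial s_p=(2s_p+1)/\beta-1/2$. This is the centering found by Ryckman \cite{R} at an edge of the Jacobi ensemble.
\end{remark}

The second result is the zero temperature case. Let
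$$\Delta_n(\Sigma)=\max_{x_1,\dots,x_n\in\Sigma}\ \prod_{i\ne j}|x_i-x_j|$$
be the discriminant of the Fekete points. Recall that $\Delta_n(S^1)=n^n$.

\begin{thm}\label{fekete}
There is a constant $C=C(\Sigma)$ such that for all $n\ge2$,
$$C^{-1}n^{n+\kappa_\infty}\le\Delta_n(\Sigma)\le C\,n^{n+\kappa_\infty},\qquad
\kappa_\infty=\sum_{p=1}^M\frac{(1-\theta_p)^2}{4(2-\theta_p)}.$$
\end{thm}

\begin{remark}
For a square, $\kappa_\infty=1/6$. In neither theorem do we prove that the bounded factor converges.
\end{remark}

For smooth curves the subject goes back to Johansson \cite{J88,J22}. He used the exterior conformal map to write \eqref{Z} as a circular average of the exponential of the Grunsky quadratic form. For $\beta=2$ and $s=0$ he showed that the ratio in Theorem \ref{main} stays bounded exactly for Weil--Petersson quasicircles, a class which excludes corners. For general $\beta$, Wiegmann and Zabrodin \cite{WZ} predicted the limit of the ratio, and Courteaut and Johansson \cite{CJ} proved their formula for sufficiently smooth curves. Smooth arcs are treated in \cite{CJV}. The formula involves the Loewner energy of the curve, together with a second energy that appears in Pommerenke's work \cite{P67} on Fekete points of analytic curves.

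The closest work to ours is that of Johansson and Viklund \cite{JV}. They considered the determinantal gas ($\beta=2$) in the \emph{interior} of a curve with corners, and found its free energy up to $o(\log n)$. They also found the leading divergence of the two energies above along the equipotentials of the curve. Evaluating the smooth formula on the equipotential of radius $1+1/n$ then predicts the value of $\kappa(0)$. The problem and this prediction come from their paper. To our knowledge, the prediction had not been proved for the gas on the curve or for Fekete points, even with error $o(\log n)$. When $\Sigma=S^1$, so that only the exponents $s_p$ matter, sharper results than Theorem \ref{main} are available \cite{CMNN}.

Our method starts from the idea of Killip \cite{K} and Ryckman \cite{R} that, in the Killip--Nenciu model, the Szeg\H{o} recursion writes the logarithm of the characteristic polynomial as a sum of martingale increments. This martingale was studied further in \cite{CMN,CN}, and its limit is exactly Gaussian \cite{CN}. Each increment is \emph{holomorphic} in the new Verblunsky coefficient. Consequently the Grunsky form of the martingale is again a martingale, although the real part of that form is indefinite. Jensen's inequality therefore compares all $\log n$ scales near a corner with a Gaussian integral at once, and without loss. What remains is to show that the last steps of the recursion cost only a bounded factor.

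Section \ref{op} recalls the model and proves the martingale estimates. Section \ref{conf} expresses the weight in \eqref{Z} through the characteristic polynomial, and Section \ref{gauss} evaluates the corresponding Gaussian integral. Theorems \ref{main} and \ref{fekete} are proved in Section \ref{part}. Throughout, $\beta\ge\beta_0$. The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\Sigma$, $s$ and $\beta_0$ unless we indicate otherwise.

\section{Orthogonal polynomials background}\label{op}

Let $\eta,\alpha_0,\alpha_1,\dots$ be independent rotation invariant complex random variables, with $|\eta|=1$ and
\begin{equation}\label{alpha}
\PP(|\alpha_k|>x)=(1-x^2)^{\beta(k+1)/2}\le e^{-\beta(k+1)x^2/2},\qquad 0\le x\le1.
\end{equation}
Put $\F_k=\sigma(\alpha_0,\dots,\alpha_{k-1})$. Let $\Phi_k$ be the monic orthogonal polynomials with Verblunsky coefficients $\alpha_k$, and let $\Phi_k^*$ be their reversals. The functions $B_k(z)=z\Phi_k(z)/\Phi_k^*(z)$ are Blaschke products. In terms of these and of $L_k=\log\Phi_k^*$, the Szeg\H{o} recursion in the unit disk $\D$ reads
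\begin{equation}\label{szego}
B_{k+1}=z\,\frac{B_k-\overline{\alpha_k}}{1-\alpha_kB_k},\qquad L_{k+1}=L_k+\log(1-\alpha_kB_k),
\end{equation}
with $B_0=z$ and $L_0=0$. We quote two facts.

\begin{thm}[\cite{KN}; see also Theorem 2.3 of \cite{K}]\label{kn}
The solutions $\zeta_1,\dots,\zeta_n$ of $\eta B_{n-1}(\zeta)=1$ are a sample from $C\beta E(n)$. Thus
$$U(z):=\sum_{j=1}^n\log(1-z/\zeta_j)=L_{n-1}(z)+V(z),\qquad V=\log(1-\eta B_{n-1}).$$
\end{thm}

All our functions $u$ on $\D$ are holomorphic and vanish at $0$. We write
$$u(z)=-\sum_{k\ge1}\frac{\xi_k}{\sqrt k}z^k,\qquad \|u\|^2=\sum_{k\ge1}|\xi_k|^2,\qquad
\|u\|_{\mathcal B}=\sup_{z\in\D}(1-|z|)|u'(z)|.$$
These are the Dirichlet and Bloch norms, and $\|u\|_{\mathcal B}\le\|u\|$.

\begin{thm}[\cite{CN}]\label{cn}
The martingale $L_k$ converges locally uniformly in $\D$ to a function $G$ whose coordinates $\xi_k$ are independent, centered, rotation invariant complex Gaussians with $\E|\xi_k|^2=2/\beta$.
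\end{thm}

The next lemma shows that this convergence holds in every $L^q$, and that $V\to0$. Given the lemma, the law of $G$ can also be read off, for every $\beta>0$, from the central limit theorem for traces in \cite{J88}.

From now on $n\ge4$ and $m=\lfloor n/2\rfloor$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable \emph{conditional on $\F_m$}.

\begin{lemma}\label{tail}
Let $q\ge2$, $h=1+q/\beta$, $z\in\D$ and $y=1-|z|$. If $X=G$, or $X=L_N$ with $N\ge m$, then
$$\|X(z)-L_m(z)\|_q\lesssim h\,(ny)^{-1/2}.$$
Moreover $\|V\|_{\mathcal B}\lesssim1$, and $\|V(z)\|_q\le C_\sigma\bigl(h/(ny)\bigr)^{\sigma}$ for each $\sigma\in(0,\frac12]$.
\end{lemma}

\begin{proof}
Suppose that $X_k$ is $\F_{k+1}$-measurable and $|X_k|\le\sigma_k|\alpha_k|$, where $\sigma_k$ is bounded and $\F_k$-measurable. We first show that $J=\sum_{k=m}^{N-1}(X_k-\E[X_k|\F_k])$ satisfies
\begin{equation}\label{burk}
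\|J\|_q^2\lesssim\frac q\beta\sum_{k=m}^{N-1}\frac{\|\sigma_k\|_{2q}^2}{k}.
\end{equation}
We use the mixture argument of \cite{PKL}, with all expectations conditional on $\F_m$. We may take $J$ real. By \eqref{alpha}, $\E e^{\lambda J-\lambda^2I/2}\le1$ for all real $\lambda$, where $I=C\sum\sigma_k^2/(\beta k)$. Integrate $\lambda$ against the centered Gaussian law of variance $1/v$, where $v=\|I\|_q$. This gives
$$\E\Bigl[(1+I/v)^{-1/2}\exp\frac{J^2}{2(I+v)}\Bigr]\le1,$$
and so $\E\exp\frac{J^2}{4(I+v)}\le2$ by Cauchy--Schwarz. Hence $\|J/\sqrt{I+v}\|_{2q}\lesssim\sqrt q$, and \eqref{burk} follows from H\"older's inequality.

By \eqref{szego} we have $|B_{k+1}-zB_k|\le4|\alpha_k|$ and $\E[B_{k+1}|\F_k]=z(1-\E|\alpha_k|^2)B_k$. Solving this linear recursion and applying \eqref{burk} to its martingale part gives
$$\|B_N(z)\|_{2q}^2\lesssim|z|^{2(N-m)}+h\sum_{k=m}^{N-1}\frac{|z|^{2(N-1-k)}}k.$$
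In particular,
\begin{equation}\label{Bbound}
\|B_{n-1}(z)\|_{2q}^2+\sum_{N\ge m}\frac{\|B_N(z)\|_{2q}^2}{N}\lesssim\frac h{ny}.
\end{equation}
Now $|\im\log(1-w)|\le\frac\pi2|w|$ on $\D$, and the increments of $L_k$ have conditional mean zero. So \eqref{burk}, \eqref{Bbound} and $|B_{n-1}|\le1$ give the stated moment bounds for $\im(L_N-L_m)$ and $\im V$.

For any holomorphic $u$, the quantity $y|u'(z)|$ is at most a constant times the mean of $|\im u|$ on the circle of radius $y/2$ about $z$. This proves the Bloch bound on $V$. It also transfers the moment bounds to $y|u'(z)|$, for $u=L_N-L_m$ and for $u=V$. Integrating from $0$ to $z$ gives the bounds on $u(z)$. The case $X=G$ follows from Fatou's lemma.
\end{proof}

Call a functional $\Psi$ \emph{admissible} if $\Psi(u)=\re\bigl(Q_0(u,u)+l(u)\bigr)+P(u)$, where $Q_0$ is complex bilinear, $l$ is complex linear and $P$ is a nonnegative Hermitian form. All three are required to be continuous for the supremum norm on some compact disk in $\D$.

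\begin{lemma}\label{jensen}
If $\Psi$ is admissible and $k\le n-1$, then
$$\E e^{\Psi(L_k)}\le\E e^{\Psi(G)}\qquad\text{and}\qquad\E e^{\Psi(L_k)}\le\E e^{\Psi(U)}.$$
\end{lemma}

\begin{proof}
Given $\F_j$, the increment $\log(1-\alpha_jB_j(z))$ is a power series in $\alpha_j$ without constant term. So is the product of its values at two points. By rotation invariance both have conditional mean zero. The same applies to $V$, as a series in $\eta$. Thus, for $X=G$ or $X=U$, the difference $v=X-L_k$ satisfies
$$\E[v(z)|\F_k]=\E[v(z)v(w)|\F_k]=0.$$
It follows that $\E[\Psi(X)|\F_k]=\Psi(L_k)+\E[P(v)|\F_k]\ge\Psi(L_k)$. Now apply Jensen's inequality.
\end{proof}

\section{Conformal mapping results}\label{conf}

Let $\phi(z)=z+O(1)$ map $\{|z|>1\}$ conformally onto the exterior of $\Sigma$. Let $z_p\in S^1$ be the preimage of $w_p$, and put
$$\gamma_p=2-\theta_p,\qquad d(z)=\min_p|z-z_p|,\qquad\Omega=\{z:|z|>1-\eps d(z)\}.$$
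Fix $0<a<\min(\frac1{20},\gamma_1,\dots,\gamma_M)$. The Grunsky kernel is
$$g(z,w)=\log\frac{\phi(z)-\phi(w)}{z-w},\qquad g(\infty,w)=0.$$

\begin{lemma}\label{geom}
If $\eps>0$ is small, then $\phi$ and $g$ continue holomorphically to $\Omega$ and $\Omega^2$. Moreover,
\begin{equation}\label{corner}
\phi(z)-w_p=c_p(z-z_p)^{\gamma_p}\bigl(1+O(|z-z_p|^a)\bigr),\qquad c_p\ne0,
\end{equation}
as $z\to z_p$ in $\Omega$. For $z,w\in\Omega$ with $|z|,|w|\le20$,
\begin{gather}
\re g(z,w)=\sum_p(\gamma_p-1)\log\bigl(|z-z_p|+|w-z_p|\bigr)+O(1),\label{g1}\\
|\partial_wg(z,w)|\lesssim\frac1{d(w)}\min\Bigl(1,\frac{d(w)}{d(z)}\Bigr)^a.\label{g2}
\end{gather}
\end{lemma}

\begin{proof}
For $|z|\ge1$, \eqref{corner} is the first term of Lehman's expansion at an analytic corner \cite{L}. The Schwarz reflection in either arc through $w_p$ is defined near $w_p$, and it differs from the reflection in the tangent line by $O(|w-w_p|^2)$. So $\phi$ continues to a truncated sector at $z_p$ of opening slightly larger than $\pi$, and \eqref{corner} persists there.

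The variable $(z-z_p)^{\gamma_p}$ ranges over a sector of opening less than $2\pi$. By Cauchy's estimate, the derivative of $\phi$ in this variable is $c_p+o(1)$ on a slightly smaller sector. Thus $\phi$ is bi-Lipschitz in this variable near $z_p$, and
$$|\phi(z)-\phi(w)|\asymp|z-w|\bigl(|z-z_p|+|w-z_p|\bigr)^{\gamma_p-1}$$
when $z$ and $w$ are both near $z_p$. Away from the $z_p$, the map $\phi$ continues across $S^1$ with nonzero derivative. It is also injective on $\{|z|\ge1\}$. By compactness, its difference quotient is $\asymp1$ on all remaining pairs once $\eps$ is small. So $\phi$ is univalent on $\Omega$. Since $\Omega\cup\{\infty\}$ is simply connected, $g$ continues, and \eqref{g1} holds.

After decreasing $\eps$ we may use these facts on the disk of radius $c\,d(w)$ about any $w\in\Omega$. By \eqref{g1}, $\re g(z,\cdot)$ has bounded oscillation on this disk, so $|\partial_wg|\lesssim1/d(w)$. If $d(w)\le d(z)/2$ and $z_p$ is closest to $w$, then $|z-w|\asymp|z-z_p|\ge d(z)$, and
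$$|\partial_wg|=\Bigl|\frac{\phi'(w)}{\phi(w)-\phi(z)}-\frac1{w-z}\Bigr|
\lesssim\frac{d(w)^{\gamma_p-1}}{d(z)^{\gamma_p}}+\frac1{d(z)}.$$
This proves \eqref{g2}.
\end{proof}

We decrease $\eps$ once more. Then, by Cauchy's estimate, each further derivative in $z$ or $w$ costs a factor $1/d(z)$ or $1/d(w)$ in \eqref{corner} and \eqref{g2}.

Let $f$ be holomorphic on $\{|z|>1\}$ with $f(\infty)=0$, and let $u,v$ be holomorphic near $\overline\D$. Integrating over a circle of radius slightly larger than one, define
$$[f,u]=-\frac1{2\pi i}\oint fu'\,dz,\qquad
Q(u,v)=\frac1{(2\pi i)^2}\oint\!\!\oint g(z,w)u'(z)v'(w)\,dz\,dw.$$
Note that $[f,\log(1-\cdot/\zeta)]=f(\zeta)$ for $|\zeta|>1$. Since $\Sigma$ is a quasicircle, the strict Grunsky inequality \cite[\S9.4]{P75} provides $\varrho<1$ with
\begin{equation}\label{grunsky}
|Q(u,u)|\le\varrho\|u\|^2.
\end{equation}
For $0<t\le1$ write $u_t(z)=u(e^{-t}z)$, and set
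\begin{gather*}
\ell(z)=\Bigl(\frac2\beta-1\Bigr)\log\phi'(z)+\frac2\beta\sum_ps_p\log\frac{\phi(z)-w_p}z,\\
H_t(u)=\re\bigl(Q(u_t,u_t)+[\ell,u_t]\bigr).
\end{gather*}
Both $H_t$ and $-H_t$ are admissible. We abbreviate $\mathcal Z_n=Z_n^\beta(\Sigma,s)/Z_n^\beta(S^1)$.

\begin{lemma}\label{lower}
$\mathcal Z_n\ge\E e^{\beta H_t(U)/2}$ for all $0<t\le1$.
\end{lemma}

\begin{proof}
Let $F(z)=\re\sum_{i,j}g(z\zeta_i,z\zeta_j)+\re\sum_j\ell(z\zeta_j)$. Then $F(e^t)=H_t(U)$, and the substitution $x_j=\phi(\zeta_j)$ gives $\mathcal Z_n=\E e^{\beta F(1)/2}$. The function $F$ is harmonic on $\{|z|>1\}\cup\{\infty\}$. By \eqref{g1} it has only logarithmic singularities on $S^1$, so it is the Poisson integral of its boundary values. The claim follows from Jensen's inequality and the rotation invariance of $C\beta E$.
\end{proof}

We next estimate how $H_t$ changes when its argument is perturbed. For $x\in[0,2\pi]$ put
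$$\delta_t(x)=t+d(e^{ix}),\qquad \omega_t(x)=\exp\Bigl(ix-\frac t2-\frac{\eps}{10}d(e^{ix})\Bigr),\qquad
d\mu_t=\frac{t^a\,dx}{\delta_t^{1+a}}.$$
Then $1-|\omega_t|\asymp\delta_t$, and $\mu_t$ has total mass $\asymp1$. Define
$$Y_t(u)^2=\int\delta_t^2\,|u'(\omega_t)|^2\,d\mu_t,\qquad
R_t(v)^2=\int(\delta_t/t)^{4a}\,|v(\omega_t)|^2\,d\mu_t.$$

\begin{lemma}\label{perturb}
For every $\epsilon>0$,
$$|H_t(u+v)-H_t(u)|\le\epsilon\,Y_t(u)^2+C_\epsilon\bigl(1+R_t(v)^2\bigr).$$
\end{lemma}

\begin{proof}
Move the contours to $z=e^t\omega_t(x)$. This curve lies in $\Omega\cap\{|z|<e^t\}$, and $d(z)\asymp\delta_t(x)$ on it. Integrating by parts in $w$ and using \eqref{g2}, we get
$$|Q(u_t,v_t)|\lesssim\int\delta_t|u'(\omega_t)|\,d\mu_t\int(\delta_t/t)^{2a}|v(\omega_t)|\,d\mu_t\lesssim Y_t(u)R_t(v).$$
In the same way, $|\partial_z\partial_wg|\lesssim1/(d(z)d(w))$ gives $|Q(v_t,v_t)|\lesssim R_t(v)^2$, and $|\ell'|\lesssim1/d$ gives $|[\ell,v_t]|\lesssim R_t(v)$.
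\end{proof}

A \emph{form of size $A$} is a Hermitian form $P(u)=\int|l(u)|^2\,d\mu(l)$, where $\mu$ is a measure of mass at most $A$ on linear functionals satisfying $|l(u)|\le\|u\|_{\mathcal B}$. We require $P$ to be continuous in the sense used for admissibility. Such a form satisfies $P(u)\le A\|u\|_{\mathcal B}^2$, and its trace on the Dirichlet space is at most $A$.

For example, $Y_t^2$ has size $O(1)$. For $t\le T\le1$ we have
$$|(u-u_{T-t})(\omega_t)|\lesssim\|u\|_{\mathcal B}\log(1+T/\delta_t),$$
so $R_t(u-u_{T-t})^2$ has size $O((T/t)^{3a})$. Similarly, $R_t(u-u_t)^2$ has size $O(1)$ and $R_t(u)^2$ has size $O(t^{-3a})$. We adopt the convention $H_\infty=Y_\infty=R_\infty=0$. Since $H_T(u)=H_t(u_{T-t})$, Lemma \ref{perturb} gives, for $T\in[t,1]\cup\{\infty\}$,
\begin{equation}\label{HT}
|H_t-H_T|\le P+C,\qquad P\text{ of size }O\bigl((\min(T,1)/t)^{3a}\bigr).
\end{equation}

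The upper bound on $\mathcal Z_n$ needs a smoothing that is accurate to second order. Put $Su=2u-u_t$. Then $(Su)_t$ has coordinates $(2e^{-tk}-e^{-2tk})\xi_k$, so $\|(Su)_t\|\le\|u\|$. By Lemma \ref{perturb} again,
\begin{equation}\label{HS}
|H_t(Su)-H_t(u)|\le P(u)+C,\qquad P\text{ of size }O(1).
\end{equation}

\begin{prop}\label{upper}
Let $n$ be large and $t=1/n$. For every $\epsilon>0$ there is a form $P$ of size $C_\epsilon$, with $P(u)\le\epsilon\|u\|^2$, such that
$$\mathcal Z_n\le\E\exp\frac\beta2\bigl(H_t(SU)+P(U)+C_\epsilon\bigr).$$
\end{prop}

\begin{proof}
We first remove the singularity of the parametrization. Let $\tau:S^1\to S^1$ be the identity, except that
$$\tau(z_pe^{iy})=z_p\exp\bigl(i\,\mathrm{sgn}(y)\,t\,|y/t|^{1/\gamma_p}\bigr)\qquad\text{for }|y|\le t.$$
Define the following kernels, extended to the diagonal by continuity:
$$g_\tau(\zeta,\zeta')=\log\Bigl|\frac{\tau\zeta-\tau\zeta'}{\zeta-\zeta'}\Bigr|,\qquad
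g^*(\zeta,\zeta')=\re g(\tau\zeta,\tau\zeta')+g_\tau(\zeta,\zeta').$$
The substitution $x_j=\phi(\tau\zeta_j)$ gives $\mathcal Z_n=\E e^{\beta W/2}$, where
\begin{gather*}
W=\sum_{i,j}g^*(\zeta_i,\zeta_j)+\sum_j\ell^*(\zeta_j),\\
\ell^*(\zeta)=\Bigl(\frac2\beta-1\Bigr)g^*(\zeta,\zeta)+\frac2\beta\sum_ps_p\log|\phi(\tau\zeta)-w_p|.
\end{gather*}
Call $\zeta$ \emph{near} $z_p$ if $|\zeta-z_p|\le2t$, and \emph{far} if it is near no $z_p$. By \eqref{g1} and the choice of $\tau$,
\begin{equation}\label{near}
g^*(\zeta,\zeta')=(\gamma_p-1)\log t+O(1)\qquad\text{if $\zeta$ and $\zeta'$ are near }z_p.
\end{equation}
Put $\chi(\zeta)=t/(t+d(\zeta))$ and $\mathcal N=\sum_j\chi(\zeta_j)^{3/2}$. We claim that
\begin{equation}\label{micro}
W\le H_t(SU)+C\mathcal N\bigl(1+\mathcal N+Y_t(U)+Y_t(SU)\bigr).
\end{equation}

To prove this, write $f(\tau\zeta)=\mathsf A_\zeta f+\mathsf E_\zeta f$, where $\mathsf A_\zeta f=2f(e^t\zeta)-f(e^{2t}\zeta)$. Then $\sum_j\mathsf A_{\zeta_j}f=[f,(SU)_t]$. The remainder $\mathsf E_\zeta$ annihilates constants, and for far $\zeta$ it is a second difference with step $t$.

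For far $\zeta$ we have $\ell^*(\zeta)-\re\mathsf A_\zeta\ell=O(\chi(\zeta)^2)$, because $|\ell''|\lesssim d^{-2}$. For near $\zeta$ this difference is bounded above, by \eqref{near}, \eqref{corner} and $s_p\ge0$. Hence
$$\sum_j\ell^*(\zeta_j)\le\re[\ell,(SU)_t]+C\mathcal N.$$

Decomposing $g$ in both variables gives
$$\sum_{i,j}g(\tau\zeta_i,\tau\zeta_j)=Q\bigl((SU)_t,(SU)_t\bigr)+2\sum_j\mathsf E_{\zeta_j}f+\sum_{i,j}(\mathsf E_{\zeta_i}\otimes\mathsf E_{\zeta_j})g,$$
where $f(w)=[g(\cdot,w),(SU)_t]$. Using \eqref{g2} on the contour of Lemma \ref{perturb}, we find
$$|f'(w)|\lesssim t^{-a}d(w)^{a-1}Y_t(SU).$$
It follows that $|\mathsf E_\zeta f|\lesssim\chi(\zeta)^{2-a}Y_t(SU)$. For near $\zeta$ this comes from integrating the bound on $f'$, and for far $\zeta$ from Cauchy's estimate for $f''$. So the middle sum is $O(\mathcal N\,Y_t(SU))$.

We treat the last sum together with $g_\tau$. By the definition of $Y_t$, we can choose points $z_p^*=\omega_t(x)$, with $|e^{ix}-z_p|\le t$, such that $t|U'(z_p^*)|\lesssim Y_t(U)$. Let
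$$g_0(\zeta,\zeta')=\re\frac{\tau\zeta-\zeta}{z_p^*-\zeta'}\quad\text{for $\zeta$ near $z_p$},\qquad
g_0(\zeta,\zeta')=0\quad\text{for far }\zeta.$$
Since $U'(z)=\sum_j(z-\zeta_j)^{-1}$, we have $\sum_{i,j}g_0(\zeta_i,\zeta_j)=O(\mathcal N\,Y_t(U))$. So \eqref{micro} will follow from
\begin{equation}\label{pair}
\bigl|\re(\mathsf E_\zeta\otimes\mathsf E_{\zeta'})g+g_\tau(\zeta,\zeta')-g_0(\zeta,\zeta')-g_0(\zeta',\zeta)\bigr|
\lesssim\chi(\zeta)^2\chi(\zeta')^2.
\end{equation}
There are four cases.

\underline{Both points far}: Only the first term is present, and we use $|\partial_z^2\partial_w^2g|\lesssim d(z)^{-2}d(w)^{-2}$.

\underline{$\zeta$ near, $\zeta'$ far}: By \eqref{g2}, the function $w\mapsto\mathsf E_{\zeta'}g(\cdot,w)$ has derivative $O(\chi(\zeta')^2t^{-a}d(w)^{a-1})$. This bounds the first term. Taylor's formula gives $g_\tau(\zeta,\zeta')=g_0(\zeta,\zeta')+O(\chi(\zeta')^2)$.

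\underline{Near different corners}: Every term is $O(1)$, by \eqref{g1}.

\underline{Near the same corner $z_p$}: The terms $g_0$ are $O(1)$. Expand $\mathsf E_\zeta\otimes\mathsf E_{\zeta'}$ into point evaluations. The evaluation at $(\tau\zeta,\tau\zeta')$ combines with $g_\tau$ to give \eqref{near}. Each other evaluation has an argument at distance $\asymp t$ from $z_p$, so by \eqref{g1} its real part is also $(\gamma_p-1)\log t+O(1)$. The coefficients sum to zero, and the logarithms cancel.

This proves \eqref{pair}, and hence \eqref{micro}. It remains to estimate $\mathcal N$. Let $\nu_p(y)$ be the number of $\zeta_j$ within distance $y$ of $z_p$. For $z=e^{-y}z_p$,
$$\frac{\nu_p(y)}y\lesssim\sum_j\frac{1-|z|^2}{|\zeta_j-z|^2}=n+2\frac{d}{dy}\re U(e^{-y}z_p).$$
Let $K\ge3$. Integrating over $[y,Ky]$ and using the monotonicity of $\nu_p$, we get
$$\nu_p(y)\lesssim Kny+|l_{p,y}(U)|,\qquad l_{p,y}(u)=\frac{u(e^{-Ky}z_p)-u(e^{-y}z_p)}{\log K}.$$
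Here $|l_{p,y}(u)|\lesssim\|u\|_{\mathcal B}$. Also $|l_{p,y}(u)|^2\le\|u\|^2/\log K$, because
$$\sum_k\frac{(e^{-yk}-e^{-Kyk})^2}k\le\log\frac{1-e^{-Ky}}{1-e^{-y}}\le\log K.$$
Now $\mathcal N\lesssim\sum_p\sum_{i\ge0}2^{-3i/2}\nu_p(2^it)$. Therefore $\mathcal N^2\lesssim K^2+P_K(U)$, where $P_K$ has size $O(1)$ and $P_K(u)\lesssim\|u\|^2/\log K$.

For any $\epsilon'>0$, the error in \eqref{micro} is at most
$$\epsilon'\bigl(Y_t(U)^2+Y_t(SU)^2\bigr)+C_{\epsilon'}(1+\mathcal N^2).$$
Choose first $\epsilon'$ small and then $K$ large.
\end{proof}

\section{Gaussian results}\label{gauss}

In this section we evaluate $\G_t=\E e^{\beta H_t(G)/2}$ and show that it is stable under perturbations of $H_t$. Regard the Dirichlet space as a real Hilbert space with inner product $\langle\cdot,\cdot\rangle$. Define a symmetric operator $\K_t$, and a vector $f^\sharp$ for each $f$ as in Section \ref{conf}, by
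$$\langle u,\K_tv\rangle=-\re Q(u_t,v_t),\qquad\langle f^\sharp,u\rangle=\re[f,u_t].$$
The operator $\K_t$ is trace class and anticommutes with multiplication by $i$. By \eqref{grunsky} its norm is at most $\varrho$. Also $\|f^\sharp\|^2=\frac1\pi\int_{|z|>e^t}|f'|^2\,d^2z$. By Theorem \ref{cn},
\begin{equation}\label{Gt}
\log\G_t=-\frac12\log\det(1+\K_t)+\frac\beta8\langle\ell^\sharp,(1+\K_t)^{-1}\ell^\sharp\rangle.
\end{equation}
Under the probability measure $\G_t^{-1}e^{\beta H_t(G)/2}\,d\PP$, the function $G$ is Gaussian with covariance $\beta^{-1}(1+\K_t)^{-1}$ and mean
$$u^*=\tfrac12(1+\K_t)^{-1}\ell^\sharp.$$

The determinant in \eqref{Gt} can be put in the same form as the second term.

\begin{lemma}\label{det}
Fix $z_0\in S^1$ different from the $z_p$, and let $b=\log\phi'-2g(\cdot,e^tz_0)$. Then
$$-\log\det(1+\K_t)=\tfrac16\langle b^\sharp,(1-\K_t)^{-1}b^\sharp\rangle.$$
\end{lemma}

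\begin{proof}
Let $\Sigma_t$ be the analytic curve with exterior map $\psi(z)=e^{-t}\phi(e^tz)$. Its Grunsky kernel is $g(e^tz,e^tw)$. So the eigenvalues of $\K_t$ are plus and minus the singular values of its Grunsky operator $\mathsf B$, and $\det(1+\K_t)=\det(1-\mathsf B\mathsf B^*)$.

We use two known descriptions of the Loewner energy $I^L$, which is M\"obius invariant. First, $I^L(\Sigma_t)=-12\log\det(1-\mathsf B\mathsf B^*)$, by \cite{TT,W}. Second, for a curve through $\infty$,
$$I^L=\frac1\pi\int\bigl|\nabla\log|F'|\bigr|^2\,d^2z,$$
where $F$ maps the two complementary domains conformally onto half-planes and fixes $\infty$ \cite{W}. We may replace $\log|F'|$ by its conjugate $\arg F'$. Thus $\pi I^L$ is the Dirichlet integral of the harmonic extension, to both sides, of the tangent angle $\vartheta$.

Apply this to the image of $\Sigma_t$ under $w\mapsto1/(w-\psi(z_0))$. Up to a constant, its tangent angle at the parameter $z\in S^1$ is
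$$\vartheta=\arg\frac{z\psi'(z)}{(\psi(z)-\psi(z_0))^2}=\im b(e^tz)+\text{const}.$$
By conformal invariance, we may compute the Dirichlet integral in the complement of $\Sigma_t$. By duality it equals
$$2\pi\sup_\sigma\Bigl(2\int\vartheta\,d\sigma+\iint\log|\psi(\zeta)-\psi(\zeta')|\,d\sigma(\zeta)\,d\sigma(\zeta')\Bigr),$$
where $\sigma$ runs over smooth signed measures of total mass zero on $S^1$. With $u=\int\log(1-\cdot/\zeta)\,d\sigma(\zeta)$, the expression in parentheses is $2\langle ib^\sharp,u\rangle-\langle u,(1+\K_t)u\rangle$. Hence
$$I^L(\Sigma_t)=2\langle ib^\sharp,(1+\K_t)^{-1}ib^\sharp\rangle=2\langle b^\sharp,(1-\K_t)^{-1}b^\sharp\rangle.\qedhere$$
\end{proof}

\begin{prop}\label{value}
For $0<t\le1$ we have $\log\G_t=\kappa\log(1/t)+O(\beta)$ and $\|u^*\|_{\mathcal B}\lesssim1$.
\end{prop}

\begin{proof}
We show that each corner supplies an approximate eigenvector of $\K_t$. Let $f_p(z)=\log(1-z_p/z)$ and $e_p=f_p^\sharp=-\log(1-e^{-t}z/z_p)$. Then $\|e_p\|_{\mathcal B}\le1$, and
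\begin{equation}\label{ep}
\langle f^\sharp,e_p\rangle=-\re f(e^{2t}z_p),\qquad\K_te_p=g(\cdot,e^{2t}z_p)^\sharp.
\end{equation}
In particular, $\|e_p\|^2=\log(1/t)+O(1)$, and $\langle e_p,e_{p'}\rangle=O(1)$ for $p\ne p'$.

Call $f^\sharp$ \emph{negligible} if
$$|f'(z)|\lesssim d(z)^{a-1}+t^ad(z)^{-a-1}\qquad\text{for }e^t\le|z|\le10.$$
In that case $\|f^\sharp\|\lesssim1$. By \eqref{ep} and radial integration, we also have $\langle f^\sharp,e_p\rangle=O(1)$.

By \eqref{corner} and \eqref{g2}, the three functions
$$\log\phi'-\sum_p(\gamma_p-1)f_p,\qquad g(\cdot,z_p)-(\gamma_p-1)f_p,\qquad g(\cdot,e^tz_0)$$
have derivatives $O(d^{a-1})$. Integrating \eqref{g2} shows that $g(\cdot,e^{2t}z_p)-g(\cdot,z_p)$ is $O(t^ad^{-a})$, so its derivative is $O(t^ad^{-a-1})$. Finally, $\log((\phi(z)-w_p)/z)=g(z,z_p)+f_p(z)$. Hence, modulo negligible vectors,
$$\K_te_p\equiv(\gamma_p-1)e_p,\qquad b^\sharp\equiv\sum_p(\gamma_p-1)e_p,\qquad\ell^\sharp\equiv\sum_p\lambda_pe_p,$$
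where $\lambda_p=\frac2\beta[(1-\frac\beta2)(\gamma_p-1)+s_p\gamma_p]=O(1)$.

Put $v=\sum_p\lambda_pe_p/\gamma_p$. Then $r=\ell^\sharp-(1+\K_t)v$ is negligible, and $2u^*=v+(1+\K_t)^{-1}r$. This gives the Bloch bound. It also gives
\begin{align*}
\langle\ell^\sharp,(1+\K_t)^{-1}\ell^\sharp\rangle
&=\langle\ell^\sharp,v\rangle+\langle v,r\rangle+\langle r,(1+\K_t)^{-1}r\rangle\\
&=\sum_p\frac{\lambda_p^2}{\gamma_p}\log\frac1t+O(1).
\end{align*}
The same computation with $v=\sum_p(\gamma_p-1)e_p/(2-\gamma_p)$ gives
$$\langle b^\sharp,(1-\K_t)^{-1}b^\sharp\rangle=\sum_p\frac{(\gamma_p-1)^2}{2-\gamma_p}\log\frac1t+O(1).$$
Inserting these in \eqref{Gt} and Lemma \ref{det} yields the coefficient \eqref{kappa}.
\end{proof}

\begin{lemma}\label{stable}
Fix $\varrho'<1$. Let $\Psi$ be admissible, with quadratic part at most $\varrho'\|u\|^2$. Suppose that $|\Psi-H_t|\le P+A$, where $P$ has size $A\ge1$. Then
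$$\E e^{\beta\Psi(G)/2}\le e^{C\beta A^2}\G_t,$$
where $C$ may depend on $\varrho'$.
\end{lemma}

\begin{proof}
Write $(\Psi-H_t)(u^*+v)=c_0+\langle l,v\rangle+\langle v,\mathsf Jv\rangle$ with $\mathsf J$ symmetric. Since $\|u^*\|_{\mathcal B}\lesssim1$, this is $O(A)$ for $\|v\|\le1$. Thus $|c_0|+\|l\|\lesssim A$. By scaling, $|\langle v,\mathsf Jv\rangle|\le P(v)$, so $\mathsf J$ has trace norm $O(A)$. Integrating against the tilted Gaussian measure gives
$$\frac{\E e^{\beta\Psi(G)/2}}{\G_t}=\Bigl(\frac{\det(1+\K_t)}{\det(1+\K_t-\mathsf J)}\Bigr)^{1/2}
\exp\Bigl(\frac{\beta c_0}2+\frac\beta8\langle l,(1+\K_t-\mathsf J)^{-1}l\rangle\Bigr).$$
For $0\le x\le1$, the operator $1+\K_t-x\mathsf J$ is bounded below by $1-\max(\varrho,\varrho')$. So the logarithm of the first factor is $O(A)$, and that of the second is $O(\beta A^2)$.
\end{proof}

\section{Partition functions}\label{part}

We now prove the main results. Let $n$ be large, $t=1/n$ and $m=\lfloor n/2\rfloor$. For $\Lambda\ge1$, put $T=T(\Lambda)=\Lambda/n$ if $\Lambda\le n$, and $T=\infty$ otherwise. Let $\mathcal O_\Lambda$ be the event on which
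$$R_T(L_{n-1}-L_m)\le1,\qquad R_T(G-L_m)\le1,\qquad R_t(SV)\le\Lambda^a.$$
On this event, the steps of the recursion after time $m$ have little effect at distances larger than $T$ from the corners.

\begin{lemma}\label{good}
For all $\Lambda$ larger than a constant, $\PP(\mathcal O_\Lambda^c\,|\,\F_m)\le3e^{-c\beta\sqrt\Lambda}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{tail}, with $\sigma=2a$, and Minkowski's inequality. Since $4a<1$, we get for $X=L_{n-1}$ or $X=G$ that
$$\|R_T(X-L_m)\|_q\lesssim h\Lambda^{-1/2},\qquad\|R_t(SV)\|_q\lesssim h^{2a}.$$
Take $q=c\beta\sqrt\Lambda$ with $c$ small. For large $\Lambda$ we have $q\ge2$ and $h\le2c\sqrt\Lambda$. The two norms are then at most $1/e$ and $\Lambda^a/e$, respectively. Now use Markov's inequality.
\end{proof}

The weight $e^{\beta H_t/2}$ has expectation of order $n^\kappa$, and its higher moments grow faster. A direct use of H\"older's inequality on $\mathcal O_\Lambda^c$ would therefore lose a power of $n$. To avoid this we raise to a higher power only the part of the weight between the scales $t$ and $T$.

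\begin{lemma}\label{holder}
Let $\Psi$ be admissible, with quadratic part at most $\frac{1+\varrho}2\|u\|^2$. Suppose that $|\Psi-H_t|\le P+C$, where $P$ has size $O(1)$. Let $X=L_{n-1}$ or $X=G$. There is a constant $r>1$ such that, for every $\Lambda\ge1$ and every event $\mathcal A\subset\mathcal O_\Lambda$,
$$\E\bigl[e^{\beta\Psi(X)/2};\mathcal A\bigr]\le e^{C\beta\Lambda^{6a}}\,\G_t^{1/r}\,
\Bigl(\E\bigl[e^{\beta H_T(L_m)/2};\mathcal A\bigr]\Bigr)^{1-1/r}.$$
\end{lemma}

\begin{proof}
Let $\Psi'=r\Psi-(r-1)(H_T-Y_T^2)$. This functional is admissible. For $r$ close to one, its quadratic part is at most $\varrho'\|u\|^2$ with a fixed $\varrho'<1$. By \eqref{HT}, it satisfies the hypothesis of Lemma \ref{stable} with $A=O(\Lambda^{3a})$. Lemmas \ref{jensen} and \ref{stable} therefore give
$$\E e^{\beta\Psi'(X)/2}\le\E e^{\beta\Psi'(G)/2}\le e^{C\beta\Lambda^{6a}}\G_t.$$
On $\mathcal O_\Lambda$, Lemma \ref{perturb} with $u=X$ and $v=L_m-X$ gives
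$$H_T(X)-Y_T(X)^2\le H_T(L_m)+C.$$
Since $\Psi=\frac1r\Psi'+(1-\frac1r)(H_T-Y_T^2)$, the claim follows from H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For bounded $n$, both partition functions lie between $e^{-C\beta}$ and $e^{C\beta}$. So we may take $n$ large. By Proposition \ref{value}, it suffices to prove that
$$e^{-C\beta}\G_t\le\mathcal Z_n\le e^{C\beta}\G_t.$$

Let $\Lambda$ run over $\Lambda_0,2\Lambda_0,4\Lambda_0,\dots$, where $\Lambda_0$ is a large constant. Let $\mathcal A_\Lambda$ be the event that $\Lambda$ is the first of these values for which $\mathcal O_\Lambda$ occurs. By Lemma \ref{good}, these events partition the probability space up to a null set.

Since $\kappa\ge0$, Lemma \ref{jensen} and Proposition \ref{value} give $\E e^{\beta H_T(L_m)/2}\le e^{C\beta}\G_t$. This includes the case $T=\infty$. If $\Lambda>\Lambda_0$, then $\mathcal A_\Lambda\subset\mathcal O_{\Lambda/2}^c$. We condition on $\F_m$ in the last factor of Lemma \ref{holder} and apply Lemma \ref{good}. For $\Psi$ and $X$ as in Lemma \ref{holder}, this gives
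\begin{equation}\label{level}
\E\bigl[e^{\beta\Psi(X)/2};\mathcal A_\Lambda\bigr]\le\exp\bigl(C\beta\Lambda^{6a}-c\beta\sqrt\Lambda\bigr)\,\G_t,\qquad\Lambda>\Lambda_0.
\end{equation}
The constants here do not depend on $\Lambda_0$, and $6a<\frac12$. For $\Lambda=\Lambda_0$ the same bound holds without the negative term.

\underline{Lower bound}: Take $\Psi=H_t$ and $X=G$. Fix $\Lambda_0$ so large that the right sides of \eqref{level} sum to at most $\G_t/2$ for every $\beta\ge\beta_0$. Assume $n\ge\Lambda_0$, and let $T=\Lambda_0/n$. By Lemma \ref{holder},
$$\tfrac12\G_t\le\E\bigl[e^{\beta H_t(G)/2};\mathcal A_{\Lambda_0}\bigr]
\le e^{C\beta}\G_t^{1/r}\bigl(\E e^{\beta H_T(L_m)/2}\bigr)^{1-1/r}.$$
Combining this with Lemmas \ref{lower} and \ref{jensen}, we obtain
$$\mathcal Z_n\ge\E e^{\beta H_T(U)/2}\ge\E e^{\beta H_T(L_m)/2}\ge e^{-C\beta}\G_t.$$

\underline{Upper bound}: Let $P$ be the form in Proposition \ref{upper}, and put
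$$\Psi(u)=H_t(Su)+\epsilon\,Y_t(Su)^2+2P(u).$$
If $\epsilon$ is a small enough constant, then \eqref{grunsky} and \eqref{HS} show that $\Psi$ satisfies the hypotheses of Lemma \ref{holder}. Recall that $U=L_{n-1}+V$ and $\|V\|_{\mathcal B}\lesssim1$. Hence $P(U)\le2P(L_{n-1})+C$, and Lemma \ref{perturb} gives
$$H_t(SU)+P(U)\le\Psi(L_{n-1})+C\bigl(1+R_t(SV)^2\bigr).$$
On $\mathcal A_\Lambda$ the last term is $O(\Lambda^{2a})$. By Proposition \ref{upper} and \eqref{level},
$$\mathcal Z_n\le\sum_\Lambda e^{C\beta\Lambda^{2a}}\,\E\bigl[e^{\beta\Psi(L_{n-1})/2};\mathcal A_\Lambda\bigr]\le e^{C\beta}\G_t.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{fekete}]
Fix $n$, and take $s=0$ and $\beta_0=1$. As $\beta\to\infty$, we have $Z_n^\beta(\Sigma,0)^{2/\beta}\to\Delta_n(\Sigma)$, $Z_n^\beta(S^1)^{2/\beta}\to n^n$ and $2\kappa/\beta\to\kappa_\infty$. Multiply the estimate in Theorem \ref{main} by $2/\beta$ and pass to the limit.
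\end{proof}

\begin{thebibliography}{99}

\bibitem{CMN} R. Chhaibi, T. Madaule and J. Najnudel, \emph{On the maximum of the C$\beta$E field}, Duke Math. J. \textbf{167} (2018).

\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali, \emph{Fisher--Hartwig asymptotics and critical moments for the circular beta ensemble}, arXiv:2611.02205.

\bibitem{CN} R. Chhaibi and J. Najnudel, \emph{On the circle, Gaussian multiplicative chaos and beta ensembles match exactly}, arXiv:1904.00578.

\bibitem{CJ} K. Courteaut and K. Johansson, \emph{Partition function for the 2d Coulomb gas on a Jordan curve}, Ann. Fenn. Math. \textbf{50} (2025).

\bibitem{CJV} K. Courteaut, K. Johansson and F. Viklund, \emph{Planar Coulomb gas on a Jordan arc at any temperature}, preprint (2025).

\bibitem{PKL} V. H. de la Pe\~na, M. J. Klass and T. L. Lai, \emph{Self-normalized processes: exponential inequalities, moment bounds and iterated logarithm laws}, Ann. Probab. \textbf{32} (2004).

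\bibitem{J88} K. Johansson, \emph{On Szeg\H{o}'s asymptotic formula for Toeplitz determinants and generalizations}, Bull. Sci. Math. \textbf{112} (1988).

\bibitem{J22} K. Johansson, \emph{Strong Szeg\H{o} theorem on a Jordan curve}, in: Toeplitz Operators and Random Matrices, Birkh\"auser, 2022.

\bibitem{JV} K. Johansson and F. Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{K} R. Killip, \emph{Gaussian fluctuations for $\beta$ ensembles}, Int. Math. Res. Not. (2008), arXiv:math/0703140.

\bibitem{KN} R. Killip and I. Nenciu, \emph{Matrix models for circular ensembles}, Int. Math. Res. Not. (2004), no. 50, 2665--2701.

\bibitem{L} R. S. Lehman, \emph{Development of the mapping function at an analytic corner}, Pacific J. Math. \textbf{7} (1957).

\bibitem{P67} Ch. Pommerenke, \emph{\"Uber die Verteilung der Fekete-Punkte} I, II, Math. Ann. \textbf{168} (1967) and \textbf{179} (1969).

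\bibitem{P75} Ch. Pommerenke, \emph{Univalent Functions}, Vandenhoeck \& Ruprecht, 1975.

\bibitem{R} E. Ryckman, \emph{Linear statistics of point processes via orthogonal polynomials}, J. Stat. Phys. \textbf{132} (2008).

\bibitem{TT} L. A. Takhtajan and L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. \textbf{183} (2006).

\bibitem{W} Y. Wang, \emph{Equivalent descriptions of the Loewner energy}, Invent. Math. \textbf{218} (2019).

\bibitem{WZ} P. Wiegmann and A. Zabrodin, \emph{Dyson gas on a curved contour}, J. Phys. A \textbf{55} (2022).

\end{thebibliography}

\end{document}
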